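# Topological defects and the Plateau problem for arbitrary target manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Γ-limit of the $p$-Dirichlet energy as $p\uparrow k$, and of the Ginzburg–Landau energy as $\varepsilon\downarrow0$, for every closed connected target manifold, in every dimension and every codimension $k\ge2$. We make no assumption on the homotopy groups of the target. Topological charges then cannot be added, so flat chains are not available. We introduce a replacement for them and prove compactness, rectifiability and approximation with sharp mass. As a consequence, the energy of minimizers concentrates on a solution of a homotopical Plateau problem.

## 1. Introduction

Let $d=n+k$ with $n\ge0$ and $k\ge2$. Let $\Omega\subset\mathbb R^d$ be a bounded smooth domain and $N\subset\mathbb R^m$ a closed connected smooth submanifold. Let $V:\mathbb R^m\to[0,\infty)$ be continuous, with $V^{-1}(0)=N$ and $\liminf_{|z|\to\infty}V(z)>0$. We study

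$$\mathcal E_p(u)=(k-p)\int_\Omega|\nabla u|^p,\qquad u\in W^{1,p}(\Omega,N),\quad k-1<p<k,$$

$$\mathcal E_\varepsilon(u)=\frac1{|\log\varepsilon|}\int_\Omega\big(|\nabla u|^k+\varepsilon^{-k}V(u)\big),\qquad u\in W^{1,k}(\Omega,\mathbb R^m).$$

We write $\mathcal E_\tau$ for either family. Limits in $\tau$ mean $p\uparrow k$ or $\varepsilon\downarrow0$, and every sequence $\tau_j$ tends to this limit. The energy on a set $A$ is $\mathcal E_\tau(u,A)$, with Hausdorff measure if $A$ has lower dimension.

The energy is expected to concentrate on an $n$-dimensional set of least weighted area, among the sets permitted by the topology of the boundary datum.

### 1.1. Previous results

- **Spheres.** For $N=S^{k-1}$, see Lin–Rivière [LR], Jerrard–Soner [JS] and Alberti–Baldo–Orlandi [ABO] for $\mathcal E_\varepsilon$, and Caselli–Freguglia–Picenni [CFP] for $\mathcal E_p$.
- **Abelian charges.** The most general Γ-convergence theorems in arbitrary dimension are due to Canevari–Orlandi [CO1] for $\mathcal E_\varepsilon$ and Canevari–Le–Oliver-Bonafoux–Orlandi [CLOO] for $\mathcal E_p$. Both assume that $N$ is $(k-2)$-connected and that $\pi_1(N)$ is Abelian. The authors of [CLOO] call this hypothesis essential to their approach, noting that there is no theory of flat chains with non-Abelian coefficients.
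- **Planar domains.** Arbitrary targets were treated for $d=k=2$ in [MRV, VV].
- **Finite fundamental group, $k=2$.** For $d=3$, minimizers concentrate on a solution of a homotopical Plateau problem. This is due to Bulanyi–Van Schaftingen–Van Vaerenbergh [BVV] and Canevari–Fu–Wang [CFW2]. Their global statements assume a strongly convex domain and data with finitely many singularities. For $d\ge4$, Canevari–Fu–Wang [CFW1] obtain from local minimizers a stationary varifold with quantized density, without a variational characterization.
- **Targets that are not highly connected.** Canevari–Orlandi [CO2] construct an object that records point singularities when $\pi_1(N)$ acts trivially. They leave higher dimensions and nontrivial actions open.

We remove all topological hypotheses on $N$, in all dimensions.

### 1.2. Charges and defects

For a free homotopy class $\sigma\in[S^{k-1},N]$, let $E(\sigma)=\inf_{\phi\in\sigma}\int_{S^{k-1}}|\nabla\phi|^k$. Say that $\sigma$ *splits* into $\sigma_1,\dots,\sigma_l$ if some continuous $N$-valued map on the closed $k$-ball minus $l$ interior points has class $\sigma$ on the boundary and class $\sigma_i$ around the $i$-th point. Following [CO1, MRV], set

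$$\|\sigma\|=\inf\Big\{\sum_iE(\sigma_i):\ \sigma\text{ splits into }\sigma_1,\dots,\sigma_l\Big\}.$$

If $\pi_1(N)$ acts on $\pi_{k-1}(N)$ with finite orbits, the *label* of a class is the class itself. Otherwise its label is its norm. Some identification is needed in the second case, because infinitely many classes can split into the same two classes. Let $\mathcal L$ be the discrete set of labels, and $0$ the label of constant maps. The norm and orientation reversal are defined on $\mathcal L$.

Unless another dimension is indicated, a *simplex* is an oriented nondegenerate $k$-simplex. For a bounded open set $U\subset\mathbb R^d$ and a compact set $X$, put $U_X=\{a:X+a\subset U\}$.

A *cochain* $q$ in $U$ assigns to each simplex $\Delta$ a measurable function

$$U_\Delta\ni a\longmapsto q(\Delta+a)\in\mathcal L,$$

defined up to null sets and compatible with replacing $\Delta$ by a translate. We write $q_j\to q$ if these functions converge in measure for every $\Delta$. A Sobolev map $u$ has a cochain $q_u$, which records the label of $u$ on $\partial\Delta+a$ (see §2).

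**Definition.** A *test* consists of a compact polyhedron $X$ of dimension at most $k-1$ and finitely many simplices $\Delta_i$ with $\partial\Delta_i\subset X$. A *realization* of the test at $a$ is a continuous map $f:X+a\to N$ with label $q(\Delta_i+a)$ on every $\partial\Delta_i+a$.

A cochain is a *defect* if every test has a realization at almost every $a$ for which the translated test lies in $U$.

A finite measure $\mu$ on $U$ *dominates* $q$ if, for all simplices $\Delta$ and Borel sets $A\subset U_\Delta$,

$$\int_A\|q(\Delta+a)\|\,da\le\int_\Delta\mu(A+y)\,d\mathcal H^k(y).\tag{1}$$

If such a measure exists, $q$ has *finite mass*.

Realizability replaces the cycle condition for chains. Since a test can be large, it also encodes global constraints, such as the entanglement of non-commuting defects.

### 1.3. Boundary data

Let $\Omega_t$ be the set where the signed distance to $\partial\Omega$, negative inside, is less than $t$. Put $\Omega_t^+=\Omega_t\setminus\overline\Omega$ and $W^{1,k-}=\bigcap_{s<k}W^{1,s}$.

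We call $g\in W^{1-1/k,k}(\partial\Omega,N)$ *admissible* if it is the trace of some $G\in W^{1,k-}(\Omega^+_{t_0},N)$ with

$$\lim_{t\downarrow0}\ \limsup_{p\uparrow k}\ \mathcal E_p(G,\Omega_t^+)=0.\tag{2}$$

Lemma 5 shows that the following data are admissible.

- Every $g\in W^{1-1/k,k}(\partial\Omega,N)$, if $N$ is $(k-2)$-connected. **For $k=2$ this covers every $N$ and every $g\in H^{1/2}(\partial\Omega,N)$.**
- For all $N$ and $k$, every *tame* $g$. This means that $g$ is locally Lipschitz off a closed smooth $(n-1)$-submanifold $\Gamma\subset\partial\Omega$, with $|\nabla g|\le C/\operatorname{dist}(\cdot,\Gamma)$. We allow Lipschitz $g$ with $\Gamma=\emptyset$.

Fix an admissible $g$ and an extension $G$. Take $t_0$ small and put $\Omega'=\Omega_{t_0}$. Let $\mathcal Q_G$ be the set of finite-mass defects in $\Omega'$ whose realizations can be chosen equal to $G$ outside $\overline\Omega$.

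### 1.4. Results

**Theorem A (structure).** *A defect $q$ of finite mass has a smallest dominating measure $|q|$, and*

$$|q|=\|\sigma\|\,\mathcal H^n\llcorner\Sigma.$$

*Here $\Sigma$ is countably $n$-rectifiable, and $\sigma(x)$ is a nonzero label attached to an orientation of the normal space at $x$. For every $\Delta$ and a.e. $a$, the simplex $\Delta+a$ meets $\Sigma$ transversally in finitely many points, and*

$$\|q(\Delta+a)\|\le\sum_{x\in\Sigma\cap(\Delta+a)}\|\sigma(x)\|.\tag{3}$$

*If there is exactly one such point $x$, then $q(\Delta+a)=\sigma(x)$, with the orientation induced by $\Delta$.*

For $q\in\mathcal Q_G$ put $\mathbf M(q)=|q|(\overline\Omega)$.

**Theorem B (Γ-convergence).** *For either family of energies the following hold.*

1. *Let $u_j$ have trace $g$ and $\sup_j\mathcal E_{\tau_j}(u_j)<\infty$. Extend $u_j$ by $G$. Along a subsequence, $q_{u_j}\to q\in\mathcal Q_G$ in $\Omega'$, the energy measures on $\overline\Omega$ converge weakly to a measure $\mu$, and $|q|\llcorner\overline\Omega\le\mu$.*
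2. *For every $q\in\mathcal Q_G$ there are maps $u_\tau$ with trace $g$ such that $q_{u_\tau}\to q$ in $\Omega$ and $\limsup_\tau\mathcal E_\tau(u_\tau)\le\mathbf M(q)$.*
3. *Without boundary conditions, both statements hold with $\mathcal Q_G$ replaced by the set of all finite-mass defects in $\Omega$, and with $\Omega'$ and $\overline\Omega$ replaced by $\Omega$.*

For tame $g$, a *classical competitor* is a pair $(Z,w)$ such that:

- $Z\subset\overline\Omega$ is compact, $Z\cap\partial\Omega=\Gamma$ and $\mathcal H^n(Z)<\infty$;
- $Z$ is a $C^1$ $n$-submanifold near $\mathcal H^n$-almost all of its points;
- $w:\overline\Omega\setminus Z\to N$ is continuous and equals $g$ on $\partial\Omega\setminus\Gamma$.

Let $\sigma_w(x)$ be the class of $w$ on a small sphere linking $Z$ at $x$.

**Theorem C (minimizers).** *Let $m_g=\inf_{\mathcal Q_G}\mathbf M\in[0,\infty]$.*

1. *The infimum of $\mathcal E_\tau$ among maps with trace $g$ converges to $m_g$.*
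2. *If $m_g<\infty$, it is attained. Along a subsequence, the energy measures of minimizers converge to $|q|\llcorner\overline\Omega$, where $q$ minimizes $\mathbf M$. The varifold $(\Sigma,\|\sigma\|)$ of $q$ is stationary in $\Omega$.*
3. *If $g$ is tame, then*
$$m_g=\inf\Big\{\int_Z\|\sigma_w\|\,d\mathcal H^n:\ (Z,w)\text{ is a classical competitor}\Big\}.$$

In particular, the limiting energy of minimizers has no diffuse part, and its density lies in a discrete set.

Under the hypotheses of [CO1, CLOO], the labels are the elements of $\pi_{k-1}(N)$ and the limit energy is theirs, up to normalization. We express convergence through intersection numbers rather than the flat norm. New cases include:

- Γ-convergence for non-Abelian targets in dimensions $d\ge3$, such as the biaxial nematic manifold $S^3/Q_8$;
- the Plateau characterization for non-Abelian $\pi_1(N)$ when $d\ge4$, and for infinite non-Abelian $\pi_1(N)$ when $d=3$;
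- Hopf defects ($N=S^2$, $k=4$) and twisted charges ($N=\mathbb{RP}^2$, $k=3$).

We do not claim convergence of the maps themselves, nor that a classical competitor attains the infimum.

**Methods and credit.** Describing singularities by their slices follows White [W], Hardt–Rivière [HR] and [CO2]. The ball construction is that of Jerrard [J] and Sandier [S]. Our rectifiability proof adapts the BV slicing argument of Jerrard–Soner and Ambrosio–Kirchheim [AK]. Homogeneous extension from skeleta is classical [B, HaL], and diamond neighbourhoods appear in [ABO].

The main new step is the upper bound. Earlier proofs add dipoles to a reference map, which requires a group law. We instead realize the defect on the skeleton of a randomly translated Voronoi complex aligned with its tangent planes.

## 2. Preliminaries

**The norm.** For $s>k-1$, a bounded subset of $W^{1,s}(S^{k-1},N)$ is precompact in $C^0$. Hence each set $\{E\le T\}$ is finite, and there is $\alpha>0$ with $E(\sigma)\ge\alpha$ for all $\sigma\ne0$. It follows that $\|\sigma\|\ge\alpha$ for $\sigma\neq0$, and that the norm takes finitely many values in each bounded interval.

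A class that splits into $\sigma_1,\dots,\sigma_l$ is represented in $\pi_{k-1}(N)$ by a product of elements of the corresponding orbits. So in both cases of the definition, *there are finitely many labels of norm at most $T$.*

The norm is subadditive. If $K_i\subset K$ are $k$-dimensional convex bodies, the $K_i$ have disjoint interiors, and $f$ is continuous on $K\setminus\bigcup_i\operatorname{int}K_i$, then

$$\|f|_{\partial K}\|\le\sum_i\|f|_{\partial K_i}\|.\tag{4}$$

To see this, fill each $K_i$ with an optimal splitting.

**The cochain of a map.** Let $\Pi:\mathcal O\to N$ be the nearest point projection from a small open tubular neighbourhood. If $X$ is a simplex of dimension at most $k-1$ and $s>k-1$, Morrey's inequality and Fubini's theorem give

$$\int_{U_X}\sup_{X+a}|u|^s\,da\le C_X\|u\|_{W^{1,s}(U)}^s.\tag{5}$$

Thus $u\in W^{1,s}(U,\mathbb R^m)$ has a continuous restriction to a.e. translate of $X$. Let $q_u(\Delta+a)$ be the label of $\Pi\circ u$ on $\partial\Delta+a$ if $u(\partial\Delta+a)\subset\mathcal O$, and $0$ otherwise. By (5), if $u_j\to u$ in $W^{1,s}$ and $u$ is $N$-valued, then $q_{u_j}\to q_u$.

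For a fixed $(k-1)$-simplex $X$ we also have, uniformly in $u$ as $\varepsilon\to0$,

$$\mathcal E_\varepsilon(u,X)\le C\quad\Longrightarrow\quad\sup_X\operatorname{dist}(u,N)=o(1).\tag{6}$$

Indeed, each point of $X$ lies in a copy of $X$ scaled by $\varepsilon$ and contained in $X$. On that copy, both $(\operatorname{osc}u)^k$ and the mean of $V(u)$ are $O(\varepsilon|\log\varepsilon|)$.

**Prisms.** Given $\Delta=[v_0,\dots,v_k]$ and $\Delta'=[v_0',\dots,v_k']$, take the standard triangulation of $\partial\Delta\times[0,1]$. Map it simplexwise affinely to $\mathbb R^d$ by $(v_i,0)\mapsto v_i$ and $(v_i,1)\mapsto v_i'$. The nondegenerate images of its $k$-simplices are the *prism simplices*. Each has an edge $[v_i,v_i']$. Their total area is therefore at most $C_\Delta\max_i|v_i-v_i'|$ when this maximum is at most $1$.

For a defect $q$ and a.e. $a$ with $\operatorname{conv}(\Delta\cup\Delta')+a\subset U$,

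$$q(\Delta''+a)=0\text{ for all prism simplices }\Delta''\quad\Longrightarrow\quad q(\Delta+a)=q(\Delta'+a).\tag{7}$$

To prove this, realize the test consisting of $\Delta$, $\Delta'$ and the prism simplices, with the degenerate images included in $X$. The pullback of the realization extends over every $k$-simplex of $\partial\Delta\times[0,1]$, which gives a homotopy.

## 3. Compactness and the lower bound

Fix $T\ge\alpha$. The truncated norm $\|\cdot\|_T=\min(\|\cdot\|,T)$ also satisfies (4). We write $r_B$ for the radius of a ball $B$.

**Lemma 1 (ball construction).** *Let $D\subset\operatorname{int}D'$ be simplices in $\mathbb R^k$. Put $\ell_0=\frac13\operatorname{dist}(D,\partial D')$ and let $0<s_0<s_1=\ell_0/T$. Consider finitely many disjoint closed balls that meet $D$ and have total radius less than $\ell_0$. Let $v$ be continuous and $N$-valued on $D'$ minus their interiors, and write $m_B=\|v|_{\partial B}\|_T$.*

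*Let $\nu$ be a measure on $D'$, and let $\Lambda$ be concave and nondecreasing with $\Lambda(0)=0$. Assume the following.*

*(a) For $s=s_0$, each of the given balls satisfies*
$$r_B\ge sm_B,\qquad\nu(\operatorname{int}B)\ge r_B\Lambda(s)/s.\tag{8}$$

*(b) Every open annulus in the domain of $v$, with radii $r<r'$ and truncated norm $m>0$, has measure at least $m\big(\Lambda(r'/m)-\Lambda(r/m)\big)$.*

*Then $\nu(D')\ge\Lambda(s_1)\|v|_{\partial D'}\|_T$.*

*Proof.* Increase $s$ from $s_0$. A ball stays fixed while $r_B>sm_B$, and then grows concentrically with $r_B=sm_B$. Condition (8) persists for fixed balls because $\Lambda(s)/s$ is nonincreasing, and for growing balls by (b).

When two balls meet, replace them by a ball that contains both and whose radius is the sum of their radii. Repeat until the balls are disjoint. This preserves (8), by (4), and happens only finitely often.

Stop when the total radius reaches $\ell_0$ or when $s=s_1$. Until then all balls lie in $D'$. In the first case $\nu(D')\ge\ell_0\Lambda(s_1)/s_1=T\Lambda(s_1)$. In the second case $\nu(D')\ge\Lambda(s_1)\sum_Bm_B$, and (4) concludes. ∎

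**Lemma 2.** *Fix a simplex $D\subset\mathbb R^k$ and $\kappa,r\in(0,1)$. For $\tau$ sufficiently close to its limit,*

$$\kappa^2\|q_v(D)\|_T\le\mathcal E_\tau(v,D)+C_D\,r\,\mathcal E_\tau(v,\partial D).\tag{9}$$

*For $\mathcal E_p$, this holds for every $N$-valued $v$ that is locally Lipschitz off finitely many interior points. For $\mathcal E_\varepsilon$, it holds for every Lipschitz $v$.*

*Proof.* Place the origin at the barycentre of $D$. Extend $v$ to $D'=(1+r)D$ so that it is constant along rays outside $D$. The right side of (9) bounds $\mathcal E_\tau(v,D')$. We may assume that it is at most $T$ and that $q_v(D)\ne0$. It suffices to show $\mathcal E_\tau(v,D')\ge\kappa\|q_v(D)\|_T-o(1)$, uniformly in $v$.

*The $p$-energy.* For $p$ near $k$, every $\phi\in W^{1,p}(S^{k-1},N)$ satisfies
$$\int_{S^{k-1}}|\nabla\phi|^p\ge\kappa\|\phi\|_T.$$
Otherwise, counterexamples with $p_j\uparrow k$ subconverge uniformly, and weakly in each $W^{1,s}$ with $s<k$. Their class is eventually a fixed $\sigma\ne0$. Lower semicontinuity then gives $E(\sigma)\le\kappa\|\sigma\|$, which is impossible.

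Integrating over spheres gives (b), with $\nu$ the energy measure and $\Lambda(s)=\kappa(\alpha s)^{k-p}$. Around each singular point with nontrivial class take the ball of radius $s_0m_B$, with $s_0$ small. It satisfies (8), by the same integration. Around the other singular points take much smaller balls, and enforce (8) by adding arbitrarily small point masses to $\nu$. Lemma 1 applies, and $\Lambda(s_1)\to\kappa$.

*The Ginzburg–Landau energy.* Choose $\varrho>0$ so that $\|D\Pi\|^k\le1/\kappa$ within distance $\varrho$ of $N$. By (6), the set $Y=\{\operatorname{dist}(v,N)\ge\varrho\}$ lies in $D$. Put
$$e=(|\nabla v|^k+\varepsilon^{-k}V(v))\,dx,\qquad\varphi=\min\big(1,(2\operatorname{dist}(v,N)/\varrho-1)_+\big).$$
For $x\in Y$ and $B_i=B(x,2^{-i}\varepsilon)$, telescoping the means of $\varphi$ with Poincaré's inequality gives
$$1=\varphi(x)\le Ce(B_0)+C\sum_{i\ge0}e(B_i)^{1/k}.$$
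So $e(B_i)\ge c2^{-i}$ for some $i$. By Vitali's lemma and merging, $Y$ is covered by the interiors of finitely many disjoint closed balls that meet $D$ and have total radius at most $\ell=C\varepsilon|\log\varepsilon|$.

Apply Lemma 1 to $\Pi\circ v$, with $\nu$ the energy measure and
$$\Lambda(s)=\kappa\log(1+s/\ell)/|\log\varepsilon|.$$
An annulus has measure at least $\kappa m\log(r'/r)/|\log\varepsilon|$, which gives (b). For small $s_0$, condition (a) holds after adding point masses of total mass at most $\ell\Lambda'(0)=o(1)$. Again $\Lambda(s_1)\to\kappa$. ∎

**Proposition 3.** *Let $\mathcal E_{\tau_j}(u_j,U)$ be bounded, and let the energy measures $\mu_j$ converge weakly in $U$ to $\mu$. Then a subsequence of $q_j=q_{u_j}$ converges to a defect $q$ dominated by $\mu$. For each test and a.e. $a$, some $\Pi\circ u_j$ is a realization.*

*Proof.* We may replace $V$ by $\min(V,1)$ in the lower bounds.

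Inequality (9) holds for $u_j$ on a.e. translate of a given $\Delta$. To see this, restrict $u_j$ to a.e. parallel $k$-plane and approximate it strongly on slightly larger simplices. For $\mathcal E_\varepsilon$ use smooth maps. For $\mathcal E_p$ use the density theorem of [B, HaL]: on a $k$-ball, with $k-1<p<k$, maps that are smooth off finite sets are dense in $W^{1,p}(\cdot,N)$. Along a subsequence, the approximations also converge in the Sobolev norm on a.e. translate of $\partial\Delta$. So (9) passes to the limit.

Integrate (9) over a compact set $A\subset U_\Delta$. The boundary term contributes at most $Cr\mu_j(U)$. Let $j\to\infty$, and then $r\to0$ and $\kappa\to1$. This gives

$$\limsup_j\int_A\|q_j(\Delta+a)\|_T\,da\le\int_\Delta\mu(A+y)\,d\mathcal H^k(y).\tag{10}$$

By (6) and Chebyshev's inequality, $\sup_{X+a}\operatorname{dist}(u_j,N)\to0$ in measure for every test polyhedron $X$. Hence (7) holds for $q_j$ outside a set of translations of vanishing measure. Applying (10) to the prism simplices gives, for $\Delta'$ close to $\Delta$,

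$$\limsup_j\big|\{a\in A:q_j(\Delta+a)\ne q_j(\Delta'+a)\}\big|\le C_\Delta\,\mu(U)\max_i|v_i-v_i'|.\tag{11}$$

Let $\chi_j$ be the indicator function of $\{a:q_j(\Delta+a)=\sigma\}$. Using (11) for translates of $\Delta$, the $L^1(A)$ distance from $\chi_j$ to its mollification at scale $t$ has upper limit $O(t)$. So $(\chi_j)$ is precompact in $L^1_{\rm loc}$. By (10), the measure of $\{a\in A:\|q_j(\Delta+a)\|\ge T\}$ has upper limit $O(1/T)$. Only finitely many labels have norm below $T$, so a subsequence of $q_j(\Delta+\cdot)$ converges in measure.

Take a diagonal subsequence over the simplices with rational vertices. By (11), it is Cauchy in measure for every simplex. Its limit $q$ satisfies (1), by (10) and monotone convergence.

Given a test, pass to a further subsequence along which the relevant convergences hold almost everywhere. Since $\mathcal L$ is discrete, for a.e. $a$ the map $\Pi\circ u_j$ is a realization for all large $j$. ∎

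## 4. Proof of Theorem A

Let $\mu$ dominate $q$. Fix an oriented $k$-dimensional subspace $P$, and give simplices in $P$ its orientation. Let $\pi$ be the orthogonal projection onto $P^\perp$. A *plane* will mean $P+z$ with $z\in P^\perp$.

If $\nu=\int\nu_z\,dz$, where $\nu_z$ is carried by $P+z$, then Fubini's theorem gives, for $\Delta\subset P$,

$$\int_\Delta\nu(A+y)\,d\mathcal H^k(y)=\int_A\nu_{\pi a}(\Delta+a)\,da.\tag{12}$$

### Step 1. Slices

We construct a Borel function $\sigma_P:U\to\mathcal L$, with $\Sigma_P=\{\sigma_P\ne0\}$ finite in a.e. plane, such that

$$\lambda_P:=\int_{P^\perp}\sum_{x\in P+z}\|\sigma_P(x)\|\,\delta_x\,dz\le\mu.$$

Moreover, for every $\Delta\subset P$ and a.e. $a$ it will satisfy

$$\|q(\Delta+a)\|\le\sum_{x\in\Delta+a}\|\sigma_P(x)\|,\qquad q(\Delta+a)=\sigma_P(x)\ \text{ if }\ \Sigma_P\cap(\Delta+a)=\{x\}.\tag{13}$$

Disintegrate $\mu=\int\mu_z\,dz+\mu^s$, where $\pi_\#\mu^s$ is singular with respect to Lebesgue measure. By (1) and (12),
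$$\|q(\Delta+a)\|\le\mu_{\pi a}(\Delta+a)\quad\text{for a.e. }a.$$
The Borel set $H=\{x:\mu_{\pi x}(\{x\})\ge\alpha\}$ is finite in a.e. plane. The following two facts hold for a.e. $a$.

(i) *If $\Delta+a$ misses $H$, then $q(\Delta+a)=0$.* After enough barycentric subdivisions, every piece has $\mu_{\pi a}$-measure less than $\alpha$, and hence label $0$. Apply (4) to a realization.

(ii) *Let $\Delta_i\subset\operatorname{int}\Delta$ be finitely many disjoint simplices whose translated interiors cover $H\cap(\Delta+a)$. Then $\|q(\Delta+a)\|\le\sum_i\|q(\Delta_i+a)\|$. If $q(\Delta_i+a)=0$ for all $i\ne1$, then $q(\Delta+a)=q(\Delta_1+a)$.* Indeed, triangulate the complement of the $\Delta_i$ and take a realization. By (i), it extends over that complement.

Fix a basis of $P$ and apply these facts to the countably many simplices with rational vertices. Let $\omega=\int\mathcal H^0\llcorner(H\cap(P+z))\,dz$. The image of $\omega\otimes\mathcal H^k$ on $H\times P$ under $(x,y)\mapsto x-y$ is absolutely continuous.

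Hence, for almost every $(x,y)$, the label $q(\Delta+x-y)$ is the same for all sufficiently small rational $\Delta$ with $y\in\operatorname{int}\Delta$. This follows from (ii), because any two such simplices contain a third in their interiors. Call the label $\sigma(x,y)$. It is measurable and invariant under rational translations of $y$, so it is almost everywhere independent of $y$.

This defines $\sigma_P$ on $H$, and we set $\sigma_P=0$ elsewhere. Shrinking $\Delta$ shows that $\|\sigma_P(x)\|\le\mu_{\pi x}(\{x\})$, so $\lambda_P\le\mu$.

By Fubini's theorem, for a.e. $a$ all pairs $(x,x-a)$ with $x\in H\cap(P+a)$ are nonexceptional, and $\partial\Delta+a$ misses $H$. Surround the points of $H\cap(\Delta+a)$ by translates of small rational simplices and apply (ii). This proves (13).

Property (13), applied to small simplices, determines $\sigma_P$ on a.e. plane. Thus $\lambda_P$ does not depend on $\mu$. Let $|q|$ be the least upper bound of all the measures $\lambda_P$. It lies below every dominating measure, and it dominates $q$ by (12) and (13).

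If $n=0$, the theorem is proved. Assume from now on that $n\ge1$.

### Step 2. Rectifiability

We work locally in $U$. Fix $\Delta\subset P$ with $B_2^P\subset\Delta\subset B_R^P$, where $B^P$ denotes balls in $P$. For small rational $r>0$ and rational $c\in P$, define

$$f_{r,c}(z)=r^{1-k}\,\mathcal H^k\{y\in B_r^P(c):q(r\Delta+y+z)\ne0\}.$$

For $v\in P^\perp$, the prism between $r\Delta$ and $r\Delta+v$ has area $Cr^{k-1}|v|$. Put $\nu=\pi_\#\mu$. By (7) and (1), for compact $A\subset P^\perp$,
$$\int_A|f_{r,c}(z+v)-f_{r,c}(z)|\,dz\le C|v|\,\nu(A+\overline B_{|v|}).$$
So $f_{r,c}\in BV$ and $|Df_{r,c}|\le C\nu$, with $C$ independent of $r$ and $c$. Let $M$ denote the Hardy–Littlewood maximal operator. The pointwise inequality for BV functions gives, off a single null set,

$$|f_{r,c}(z)-f_{r,c}(z')|\le C|z-z'|\big(M\nu(z)+M\nu(z')\big).\tag{14}$$

Let $A_l$ be the set of nonexceptional $z$ for which $M\nu(z)\le l$ and the points of $\Sigma_P\cap(P+z)$ are $1/l$-separated. These sets cover almost all $z$.

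Take nearby points $y+z$ and $y'+z'$ of $\Sigma_P$, with $z,z'\in A_l$ and $0<|y-y'|<1/(2l)$. Choose rational $r,c$ with
$$\tfrac12|y-y'|<(R+2)r<|y-y'|,\qquad|c-y|<r.$$
Every simplex in the definition of $f_{r,c}(z)$ meets $\Sigma_P$ exactly at $y+z$. Every simplex in the definition of $f_{r,c}(z')$ misses $\Sigma_P$. By (13),
$$f_{r,c}(z)=\mathcal H^k(B_1^P)\,r,\qquad f_{r,c}(z')=0.$$
Now (14) gives $|y-y'|\le Cl|z-z'|$. So, after discarding a null set of planes, $\Sigma_P$ lies in countably many Lipschitz graphs over $P^\perp$.

By the area formula, $\lambda_P=\|\sigma_P\|J_P\,\mathcal H^n\llcorner\Sigma_P$, where $J_P(x)$ is the Jacobian of $\pi$ on the approximate tangent space $T_x$. All $\lambda_P$ lie below the finite measure $\mu$, so their supremum is attained on a countable family of subspaces. We may take this family dense. Therefore
$$|q|=\theta\,\mathcal H^n\llcorner\Sigma,$$
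with $\Sigma$ countably rectifiable and $\theta>0$. For every $P$, almost every plane meets $\Sigma_P$ only inside $\Sigma\cap\{J_P>0\}$.

### Step 3. Independence of the slicing direction

We claim that a.e. $x\in\Sigma$ with $J_P(x)>0$ has the following property. For every $\Delta\subset P$ with $0\in\operatorname{int}\Delta$, and all sufficiently small $\beta>0$,

$$\big|\{b\in B_\beta:q(r\Delta+x+rb)\ne\sigma_P(x)\}\big|\to0\quad\text{as }r\to0.\tag{15}$$

Up to a null set, split $\Sigma\cap\{J_P>0\}$ into countably many Borel sets $A$, each contained in a $C^1$ graph over $P^\perp$, with $\sigma_P$ constant on each. For a.e. $x\in A$, the point $\pi x$ is a density point of $\pi A$, and $|q|(B_r(x)\setminus A)=o(r^n)$.

The first fact shows that $r\Delta+x+rb$ meets $A$ in exactly one point, except for a set of $b\in B_\beta$ of vanishing measure. The second, together with $\lambda_P\le|q|$, shows that it misses $\Sigma_P\setminus A$, with the same kind of exception. Now (13) gives (15).

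Let $P$ and $P'$ both be transverse to $T_x$, at a point where (15) holds for both and $|q|$ has approximate tangent space $T_x$. Let $\Delta'$ be the projection of $\Delta$ to $P'$ along $T_x$. The prism simplices $\Delta''$ lie in $\partial\Delta+T_x$, which is at positive distance from $T_x$. For small $\beta$, (1) gives

$$\big|\{b\in B_\beta:q(r\Delta''+x+rb)\ne0\}\big|\le Cr^{-n}|q|\big(x+r(\Delta''+B_\beta)\big)\to0.$$

By (7) and (15), $\sigma_P(x)=\sigma_{P'}(x)$ whenever $P$ and $P'$ induce the same orientation on $\mathbb R^d/T_x$.

Define $\sigma(x)$ as this common value over the countable dense family. For any other $P$, it agrees with $\sigma_P$ almost everywhere on $\{J_P>0\}$. Finally, $\theta=\|\sigma\|\sup_PJ_P=\|\sigma\|$. In particular $\mathcal H^n(\Sigma)<\infty$. The remaining assertions follow from (13) and the area formula. ∎

## 5. Boundary data and the proof of Theorem B(1)

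To treat both energies together, put $L=|\log\varepsilon|/\varepsilon$ and define

$$F_p(t)=(k-p)t^p,\qquad F_\varepsilon(t)=\frac{t\min(t,L)^{k-1}}{|\log\varepsilon|},\qquad I_\tau(w,A)=\int_AF_\tau(|\nabla w|).$$

Each $F_\tau$ is nondecreasing, and direct computation gives

$$F_\tau(ct)\le c^kF_\tau(t)\ \ (c\ge1),\qquad\sup_t\frac{F_\tau(t)}{1+t^k}\to0,\qquad\int_0^RF_\tau(c/r)\,r^{k-1}dr\to c^k\ \ (c\ge0,\ R>0).\tag{16}$$

Also $F_\varepsilon\le CF_p$ for $p=k-1/\log L$. Thus (2) holds with $I_\tau$ in place of $\mathcal E_p$.

**Lemma 4.** *Let $U$ be bounded and smooth, and let $w\in W^{1,k-}(U,N)$ have trace in $W^{1-1/k,k}$. There are $u_\varepsilon\in W^{1,k}(U,\mathbb R^m)$ with the same trace, converging to $w$ in $W^{1,s}$ for all $s<k$, such that, uniformly in $A\subset U$,*
$$\mathcal E_\varepsilon(u_\varepsilon,A)\le I_\varepsilon(w,A)+o(1)\big(1+I_\varepsilon(w,U)\big).$$

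*Proof.* Let $u_0\in W^{1,k}\cap L^\infty$ have the same trace as $w$. Extend $v=w-u_0$ by zero, and put $O_t=\{M|\nabla v|>t\}$. Lipschitz truncation [DMS] gives uniformly bounded maps $v_t$ that vanish on $\partial U$, satisfy $|\nabla v_t|\le Ct$, and equal $v$ a.e. off $O_t$.

Since $|O_t|\le Ct^{-1}\int_{\{|\nabla v|>t/2\}}|\nabla v|$,
$$\int_{1/\varepsilon}^{L/2}t^k|O_t|\,\frac{dt}t\le C\int|\nabla v|\min(|\nabla v|,L)^{k-1}\le C|\log\varepsilon|\big(1+I_\varepsilon(w,U)\big).$$
The interval has $dt/t$-measure tending to infinity. So for some $t$ in it,
$$t^k|O_t|=o(|\log\varepsilon|)\big(1+I_\varepsilon(w,U)\big).$$

Put $u_\varepsilon=u_0+v_t$. On $O_t$, the unnormalized energy density is at most $C(t^k+|\nabla u_0|^k)$. Off $O_t$ we have $u_\varepsilon=w$ and $|\nabla w|\le\max(L,2|\nabla u_0|)$. This proves the energy bound. Finally, $\int|\nabla(v_t-v)|^s\le C\int_{O_t}(M|\nabla v|)^s\to0$ for $1<s<k$. ∎

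**Lemma 5.** *The two classes of data listed in §1.3 are admissible.*

*Proof.* If $g$ is tame, then $g\in W^{1-1/k,k}$ by the Gagliardo–Nirenberg inequality. Take $G$ constant along normal lines. Then $\mathcal E_p(G,\Omega_t^+)\le Ct$.

Now let $N$ be $(k-2)$-connected. Let $u_0\in W^{1,k}\cap L^\infty$ extend $g$ to the collar. The projection method of Hardt–Lin [HL, §6] provides retractions $\varrho_y$ onto $N$, for small $y\in\mathbb R^m$, with
$$|\nabla\varrho_y(z)|\le C/\operatorname{dist}(z-y,\mathcal X),$$
where $\mathcal X$ is a finite union of $(m-k)$-dimensional polyhedra. For a.e. $y$, the map $G=\varrho_y\circ u_0$ lies in $W^{1,k-}$ and has trace $g$.

Cover $\mathcal X$ by the zero sets of finitely many affine surjections $\ell_i:\mathbb R^m\to\mathbb R^k$, with linear parts $\ell_i'$. Let $\nu_{i,t}$ be the image of $(1+|\nabla u_0|^k)\,dx\llcorner\Omega_t^+$ under $\ell_i\circ u_0$. Uniformly in $p$,
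$$\mathcal E_p(G,\Omega_t^+)\le C\sum_i(k-p)\int|z-\ell_i'y|^{-p}\,d\nu_{i,t}(z)\le C\sum_iM\nu_{i,t}(\ell_i'y).$$
The measures $\nu_{i,t}$ decrease to zero as $t\downarrow0$. By the weak-type maximal inequality, the right side tends to zero for a.e. $y$. ∎

*Proof of Theorem B(1).* For $\mathcal E_p$, apply Proposition 3 in $\Omega'$ to the extended maps. The realizations equal $G$ outside $\overline\Omega$. By (2), the limit of the collar energies gives no mass to $\overline\Omega$. Hence $|q|\llcorner\overline\Omega\le\mu$.

For $\mathcal E_\varepsilon$, reflect $G$ across $\partial\Omega'$ along normal lines and apply Lemma 4 in the doubled collar. This gives maps $G_\varepsilon\to G$ in $W^{1,s}$ with trace $g$, whose energies satisfy the analogue of (2). Apply Proposition 3 to $u_j$ extended by $G_{\varepsilon_j}$.

These maps differ from the extensions by $G$ by a sequence tending to zero in $W^{1,s}(\Omega')$. By (5), the extensions by $G$ have the same limit cochain, and their projections also provide realizations. We conclude as before. ∎

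## 6. The upper bound

**Proposition 6.** *Let $q\in\mathcal Q_G$, let $(\tau_i)$ be a sequence, let $\mathcal T$ be a finite set of simplices, and let $\zeta>0$. There is $w\in W^{1,k-}(\Omega,N)$ with trace $g$ such that*
$$\liminf_iI_{\tau_i}(w,\Omega)\le\mathbf M(q)+\zeta$$
*and, for every $\Delta\in\mathcal T$,*
$$\big|\{b\in\Omega_\Delta:q_w(\Delta+b)\ne q(\Delta+b)\}\big|\le\zeta.$$

*Proof.* Write $\lambda=|q|$. We choose parameters in the order $\eta,\delta,\rho,h,a,\gamma$. Constants $C$ depend only on $d$, $N$, $\Omega$ and $\lambda(\Omega')$.

### Step 1. A complex aligned with the defect

Fix a small $\eta>0$. Choose $\delta\le\eta^2$ with
$$\lambda(\Omega_\delta^+)\le\eta,\qquad\limsup_\tau I_\tau(G,\Omega_\delta^+)\le\eta.$$
By Theorem A and inner regularity, there are finitely many disjoint compact sets $\Sigma_j\subset\Sigma\cap\overline\Omega$ and $n$-planes $T_j$ such that
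$$|T_x-T_j|\le\eta\ \text{ on }\Sigma_j,\qquad\lambda\Big(\Omega_\delta\setminus\bigcup_j\Sigma_j\Big)\le2\eta.$$
Fix $\rho<\delta/20$ such that the $3\rho$-neighbourhoods of the $\Sigma_j$ are disjoint.

Let $h\ll\rho$. In the $2\rho$-neighbourhood of $\Sigma_j$, take the points of a cubic lattice of spacing $h$ that has $T_j$ as a coordinate plane. Outside $\Omega_{\delta/4}$, take the points of $h\mathbb Z^d$. Then add points one at a time, each at distance more than $\sqrt d\,h$ from all previous points, for as long as possible.

The Voronoi cells of the resulting set form a complex of convex polytopes of diameter at most $Ch$. Each ball of radius $h$ meets at most $C$ faces. The complex is a cubical grid within distance $3\rho/2$ of each $\Sigma_j$, and also outside $\Omega_{\delta/3}$. We will need no control on the shapes of the other faces.

Let $W$ be the union of the cells that meet $\overline{\Omega_{\delta/2}}$. Each flag of faces $K_0\subset\dots\subset K_d$ of $W$, with barycentres $b_0,\dots,b_d$, defines a *flag simplex* $[b_0,\dots,b_d]$. It also defines an $n$-dimensional *dual simplex* $S=[b_k,\dots,b_d]$. For a $k$-face $K$, let $K^*$ be the union of the dual simplices with $K_k=K$. Then $\mathcal H^n(K^*)\le Ch^n$. Put $Z^*=\bigcup_KK^*$.

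Define a retraction $\Phi$ of $W\setminus Z^*$ onto the $(k-1)$-skeleton by setting, on each flag simplex,

$$\Phi\Big(\sum_{i=0}^dt_ib_i\Big)=\frac{\sum_{i<k}t_ib_i}{\sum_{i<k}t_i}.\tag{17}$$

This is the composition of the radial projections from $b_d,\dots,b_k$.

### Step 2. Choice of a translation

Write $\mathbb E$ for the mean over $a\in B_\rho$. We estimate three quantities.

*The mass.* For a $k$-face $K$ put
$$m_K(a)=\sum_{x\in\Sigma\cap(K+a)}\|\sigma(x)\|,\qquad m(a)=\sum_Km_K(a)\,\mathcal H^n(K^*).$$
Let $J_K$ be the Jacobian $J_P$ for the direction $P$ of $K$. By (12) and the area formula,
$$\mathbb E\,m=\int_{\Omega_\delta}\sum_KJ_K(x)\,\mathcal H^n(K^*)\frac{\mathcal H^k(K\cap B_\rho(x))}{|B_\rho|}\,d\lambda(x).$$

The integrand is at most $C$ everywhere. For $x\in\Sigma_j$ the grid is cubical, so $\mathcal H^n(K^*)=h^n$. In each coordinate direction, the weights multiplying $J_K(x)$ then sum to $1+O(h/\rho)$. We have $J_K(x)\le1$ for the direction $T_j^\perp$, and $J_K(x)\le C\eta$ for all other directions. Hence, for small $h$,

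$$\mathbb E\,m\le\mathbf M(q)+C\eta.\tag{18}$$

*The boundary layer.* Put
$$\beta_\tau(a)=\sum_Kh^{d-\dim K}\int_{K+a}F_\tau(|\nabla G|)\,d\mathcal H^{\dim K},$$
where the sum runs over all faces of the cubes that touch $\partial W$. By Fubini's theorem and Fatou's lemma,

$$\mathbb E\liminf_i\beta_{\tau_i}\le C\limsup_\tau I_\tau(G,\Omega_\delta^+)\le C\eta.\tag{19}$$

*The simplices of $\mathcal T$.* Fix $\Delta\in\mathcal T$ and let $A=\{c:\Delta+c\subset\Omega_\rho\}$. The $c\in A$ for which $\partial\Delta+c$ misses $Z^*$ form an open set of full measure. In this set choose finitely many nonoverlapping closed cubes $Q_l$, with centres $c_l$ and diameters at most $\rho$.

The successive radial projections deform $\partial\Delta+c_l$ to its image under $\Phi$. In each flag simplex, the deformation takes place in a bounded number of convex polytopes of dimension at most $k$. These are the cones over the successive projected images of the facets of $\Delta+c_l$. Their union $Y_l$ satisfies
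$$\mathcal H^k(Y_l\cap B_\rho(x))\le Ch^k(\rho/h)^{k-1}\,\mathbf 1_{\{\operatorname{dist}(x,\partial\Delta+c_l)\le2\rho\}}.$$
Triangulate $Y_l$ so that $\partial\Delta+c_l$ and its image under $\Phi$ lie in the $(k-1)$-skeleton.

Call $l$ *bad for $a$* if some $k$-simplex of $Y_l+a$ has nonzero label. By (1),
$$\mathbb E\sum_{l\text{ bad}}|Q_l|\le\frac1{\alpha|B_\rho|}\int\sum_l|Q_l|\,\mathcal H^k(Y_l\cap B_\rho(x))\,d\lambda(x)\le C_\Delta\,\rho^{-d}\,h\rho^{k-1}\,\rho^{n+1}=C_\Delta h.$$

Call $c\in A$ *good for $a$* if it lies in some $Q_l$ with $l$ not bad and
$$q(\Delta+c+a)=q(\Delta+c_l+a).$$
Let $e(a)$ be the measure of the set of $c\in A$ that are not good, summed over $\Delta\in\mathcal T$. First take $h$ small. Then take the cubes small enough, and covering enough of $A$. Since translation is continuous in measure, we obtain

$$\mathbb E\,e\le\eta^2.\tag{20}$$

*The choice of $a$.* Form one test from the following:

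- triangulations of the $k$-faces of $W$, with their $(k-1)$-skeleta;
- the triangulations of all the $Y_l$, with their $(k-1)$-skeleta;
- all the simplices $\Delta+c_l$.

Let $C_0=C_0(d,N)$ be the constant in (24) below. By (18)–(20), a set of $a\in B_\rho$ of positive measure satisfies

$$m(a)+C_0\liminf_i\beta_{\tau_i}(a)+e(a)/\eta\le\mathbf M(q)+C\eta.\tag{21}$$

Choose such an $a$ outside the relevant null sets. Then (3) holds for the simplices of the test, and the test has a realization $f$ equal to $G$ outside $\overline\Omega$. Moreover, the restrictions of $G$ to the translated faces in the boundary layer lie in $W^{1,k-}$ and have compatible traces.

From now on, $W$, its faces, $Z^*$ and $\Phi$ denote their translates by $a$. By (3) and (4),

$$\|f|_{\partial K}\|\le m_K(a)\quad\text{for every }k\text{-face }K.\tag{22}$$

If $l$ is not bad, the restriction of $f$ to the $(k-1)$-skeleton of $Y_l+a$ extends to $Y_l+a$. So $f\circ\Phi$ and $f$ are homotopic on $\partial\Delta+c_l+a$. The class of $f\circ\Phi$ on $\partial\Delta+c+a$ is constant for $c\in Q_l$. Consequently,

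$$f\circ\Phi\ \text{ has label }\ q(\Delta+c+a)\ \text{ on }\ \partial\Delta+c+a\ \text{ for every good }c.\tag{23}$$

### Step 3. Gluing to $G$

Let $\tilde f$ be an $N$-valued Lipschitz map, uniformly close to $f$ on the $(k-1)$-skeleton of $W$. Let $\chi$ be a Lipschitz cutoff, equal to $1$ on $\partial W$ and to $0$ at distance at least $h/4$ from $\partial W$.

Set $w_1=G$ on $\Omega_\delta\setminus\operatorname{int}W$. On a $k$-face $K\not\subset\partial W$, let $x'$ be the radial projection of $x$ to $\partial K$ from the barycentre, and set
$$w_1(x)=\Pi\big(\tilde f(x')+\chi(x)(f-\tilde f)(x')\big).$$
These definitions agree on common faces. Extend $0$-homogeneously from the barycentres, successively over the faces of dimension $k+1,\dots,d$ that are not contained in $\partial W$. This gives $w_1\in W^{1,k-}(\Omega_\delta,N)$.

Let $R$ consist of $\partial W$, the part of the $k$-skeleton where $\chi>0$, and the successive cones over these sets. It lies in the cubes that touch $\partial W$, so it misses $\Omega$. On $W\setminus(R\cup Z^*)$ we have $w_1=\tilde f\circ\Phi$.

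On the part of a $k$-face $K\not\subset\partial W$ where $\chi>0$, we have $|\nabla w_1(x)|\le C|\nabla G(x')|+C'$, with $C'$ independent of $\tau$. For a cubical face $K\not\subset\partial W$ of dimension $j>k$, the first property in (16) gives
$$I_\tau(w_1,R\cap K)\le Ch\int_0^1t^{j-1-k}\,dt\ \ I_\tau(w_1,R\cap\partial K).$$
Summing over the faces,

$$I_\tau(w_1,R)\le C_0\beta_\tau(a)+o(1).\tag{24}$$

### Step 4. Inserting optimal cores

Let $S\subset K^*$ be a dual simplex, where $K\not\subset\partial W$. Use orthogonal coordinates $(x,y)$, with $x$ in the affine hull of $S$ and $y\in\mathbb R^k$. Define the diamond
$$D_S=\{(x,y):x\in S,\ |y|<r(x)\},\qquad r(x)=\gamma\operatorname{dist}(x,\partial S).$$
If $n=0$, take $r=\gamma$.

On a flag simplex containing $S$, the barycentric coordinates $t_0,\dots,t_{k-1}$ are linear functions of $y$ alone. For $i\ge k$ and $x\in S$ we have $t_i\ge c'\operatorname{dist}(x,\partial S)-C'|y|$, with constants depending on the complex. Hence, for small $\gamma$, the diamond $D_S$ lies in the union of the flag simplices containing $S$, and it misses $R$. In particular the diamonds are disjoint.

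By (17), on $D_S$ the point $\Phi(x,y)$ is the point of $\partial K$ whose $y$-coordinate lies on the ray through $y$. Therefore
$$w_1(x,y)=\phi(y/|y|)\quad\text{on }D_S,$$
where $\phi$ is Lipschitz and $\|\phi\|=\|f|_{\partial K}\|$.

By the definition of the norm, $\phi$ has an extension $\psi$ to the unit $k$-ball, with values in $N$, that is locally Lipschitz off finitely many interior points. We can take $\psi$ to be $0$-homogeneous near those points, with smooth profiles $\phi_i$ satisfying
$$\sum_i\int_{S^{k-1}}|\nabla\phi_i|^k\le\|\phi\|+\gamma.$$

Put $w_2(x,y)=\psi(y/r(x))$ on each $D_S$, and $w_2=w_1$ elsewhere. Then $w_2\in W^{1,k-}$, and on $D_S$,
$$|\nabla w_2|\le(1+\gamma)\,r^{-1}|\nabla\psi|(y/r).$$
By (16) and dominated convergence,

$$\limsup_\tau I_\tau(w_2,D_S)\le(1+\gamma)^k\big(\|f|_{\partial K}\|+\gamma\big)\mathcal H^n(S).\tag{25}$$

Consider the part of a flag simplex outside $R$ and the diamonds. There (17) gives
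$$|\nabla w_2|\le C'/\operatorname{dist}(\cdot,S)\le C''/\operatorname{dist}(\cdot,\partial S),$$
with constants independent of $\tau$. Since $\partial S$ has codimension $k+1$, this bound lies in $L^k$. If $n=0$, the gradient is bounded there. By (16), this region contributes $o(1)$. This is why the shapes of the faces do not matter.

Combining (21), (22), (24) and (25), and taking $\gamma$ small, we get
$$\liminf_iI_{\tau_i}(w_2,\Omega_\delta)\le\mathbf M(q)+C\eta.$$

The set of $b$ for which $\partial\Delta+b$ meets a diamond has measure tending to zero with $\gamma$. Also $e(a)\le C\eta$ by (21). So, by (23), $q_{w_2}(\Delta+b)=q(\Delta+b)$ for all $b\in\Omega_\Delta$ outside a set of measure $C\eta$.

### Step 5. Restoring the boundary condition

Since $\delta\le\eta^2$, there is a $(1+C\eta)$-bi-Lipschitz diffeomorphism $\Psi:\overline{\Omega_{-\delta}}\to\overline{\Omega_\delta}$ that preserves normal lines and is the identity on $\Omega_{-\eta}$.

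Put $w=w_2\circ\Psi$ on $\Omega_{-\delta}$. On $\Omega\setminus\Omega_{-\delta}$, let $w$ be the reflection of $G$ across $\partial\Omega$. The traces match on $\partial\Omega_{-\delta}$, and $w$ has trace $g$. The energy bound increases by at most $C\eta$.

The cochain is unchanged on simplices contained in $\Omega_{-\eta}$. The remaining $b\in\Omega_\Delta$ have measure tending to zero with $\eta$. Taking $\eta$ small proves the proposition. ∎

*Proof of Theorem B(2).* Enumerate the simplices with rational vertices as $\Delta_l$, and put
$$\mathrm d(q,q')=\sum_l2^{-l}\big|\{a\in\Omega_{\Delta_l}:q(\Delta_l+a)\ne q'(\Delta_l+a)\}\big|.$$
Proposition 6, followed by Lemma 4 in the Ginzburg–Landau case, shows that
$$\inf_{u|_{\partial\Omega}=g}\Big[\mathrm d(q_u,q)+\big(\mathcal E_\tau(u)-\mathbf M(q)\big)_+\Big]$$
has lower limit zero along every sequence $\tau_i$. So it tends to zero. Choose $u_\tau$ that nearly attain the infimum.

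Convergence then holds on rational simplices. It extends to all simplices by (11) and the corresponding estimate for $q$, which follows from (1) and (7). ∎

*Proof of Theorem B(3).* Compactness and the lower bound follow from Proposition 3 and Theorem A.

For the upper bound, repeat the construction without $G$. Take the $\Sigma_j$ compactly contained in $\Omega$, and let $W$ be the union of the cells that meet $\overline{\Omega_{-\delta/2}}$. Omit the boundary layer, set $w_1=\tilde f\circ\Phi$, and insert the cores of Step 4. Finally, restrict to $\Omega_{-\delta}$ and pull back by a $(1+C\eta)$-bi-Lipschitz diffeomorphism $\Omega\to\Omega_{-\delta}$ that fixes $\Omega_{-\eta}$. All remaining estimates are unchanged. ∎

## 7. Proof of Theorem C

**Convergence.** Parts (1) and (2) of Theorem B show that the infima converge to $m_g$. In particular, $m_g$ does not depend on $G$.

Suppose $m_g<\infty$. Minimizers $u_\tau$ exist by the direct method. Along a subsequence, Theorem B(1) gives $q\in\mathcal Q_G$ and a measure $\mu$ with
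$$|q|\llcorner\overline\Omega\le\mu,\qquad\mu(\overline\Omega)=m_g\le\mathbf M(q).$$
Thus $q$ minimizes $\mathbf M$, and $\mu=|q|\llcorner\overline\Omega$.

**Stationarity.** We use an argument of Ambrosio–Soner [AS]. Let $e_\tau$ be the normalized energy density. Inner variations give $\operatorname{div}(e_\tau\,\mathrm{Id}-B_\tau)=0$, where
$$B_p=(k-p)\,p\,|\nabla u|^{p-2}\nabla u^{\mathsf T}\nabla u,\qquad B_\varepsilon=\frac{k}{|\log\varepsilon|}|\nabla u|^{k-2}\nabla u^{\mathsf T}\nabla u.$$
These matrices are positive semidefinite, with trace at most $ke_\tau$. Passing to a further subsequence, we obtain
$$\operatorname{div}\big((\mathrm{Id}-B)\mu\big)=0\ \text{ in }\Omega,\qquad B\ge0,\quad\operatorname{tr}B\le k.$$

Blow up at a Lebesgue point $x$ of $B$ at which $\mu$ has approximate tangent space $T_x$. The tensor $(\mathrm{Id}-B(x))\,\mathcal H^n\llcorner T_x$ is divergence free, so $B(x)$ is the identity on $T_x^\perp$. This space has dimension $k$. Positivity and the trace bound then force $B(x)=0$ on $T_x$.

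Hence $\mathrm{Id}-B(x)$ is the orthogonal projection onto $T_x$, and the divergence identity says that the varifold is stationary.

**Classical competitors.** Let $g$ be tame and take $G$ constant along normal lines. Then $G$ is continuous off the smooth $n$-manifold $Z_G$ formed by the normal segments over $\Gamma$.

Let $(Z,w)$ be a classical competitor, and extend $w$ by $G$. Almost every translate of a $(k-1)$-dimensional polyhedron misses $Z\cup Z_G$. So $w$ defines a defect $q_w$ and realizes all its tests.

By the area formula, almost every translate of a simplex meets $Z\cup Z_G$ transversally in finitely many regular points. If $\int_Z\|\sigma_w\|\,d\mathcal H^n$ is finite, then (4) and (12) show that $\|\sigma_w\|\,\mathcal H^n\llcorner(Z\cup Z_G)$ dominates $q_w$. Whenever $q_w$ has finite mass, (13) identifies its slice labels with those of $\sigma_w$, so that
$$\mathbf M(q_w)=\int_Z\|\sigma_w\|\,d\mathcal H^n.$$
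Therefore $m_g$ is at most the classical infimum.

For the converse, assume $m_g<\infty$ and apply Proposition 6 to a minimizer $q$ and a sequence $p_i\uparrow k$. In Step 2 we may also require that all faces be transverse to $Z_G$, since this holds for a.e. $a$.

The resulting map $w$ is a classical competitor. Indeed, before Step 5 its singular set consists of polyhedra of dimension at most $n$, the part of $Z_G$ outside $W$, and iterated cones over the transverse intersections of $Z_G$ with the faces of $\partial W$. This set has finite $\mathcal H^n$-measure and is a $C^1$ $n$-manifold near almost all its points. Step 5 preserves these properties and makes $w$ constant along normal lines near $\partial\Omega$.

Apply Theorem B(1) to the constant sequence $w$, along a subsequence that attains the lower limit of the energies. This gives
$$\int_Z\|\sigma_w\|\,d\mathcal H^n=\mathbf M(q_w)\le\liminf_i\mathcal E_{p_i}(w)\le m_g+\zeta.$$
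Since $\zeta>0$ is arbitrary, the proof is complete. ∎
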